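# One-island localisation for the parabolic Anderson model with white noise in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\xi$ be white noise on $\mathbb R^d$, $d\in\{2,3\}$. We prove that at large times the solution of the renormalised parabolic Anderson model concentrates on a single island. We identify the shape of the island, the law of its position and the fluctuations of the total mass. We also prove Poisson statistics for the extreme eigenvalues of $\Delta+\xi$ in large boxes and determine the shape of the eigenfunctions. Finally, we prove spectral and dynamical Anderson localisation on a half-line of energies.

## 1. Introduction

Hairer and Labbé [HL15, HL18] constructed the parabolic Anderson model
$$\partial_tu=Hu,\qquad H=\Delta+\xi:=\lim_{\varepsilon\to0}(\Delta+\xi_\varepsilon-c_\varepsilon),$$
on $\mathbb R^2$ and $\mathbb R^3$. Here $\xi_\varepsilon$ is a mollification of $\xi$ and $c_\varepsilon\to\infty$. The main question about this model is whether, and how, the solution and the eigenfunctions localise. With our sign convention, low energies correspond to the top of the spectrum of $H$.

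### Previous results

- The operator was constructed in finite volume in [AC, La, MvZ], among others, and on $\mathbb R^2$ and $\mathbb R^3$ in [HsL2].
- The first-order asymptotics of the top eigenvalues in a large box are due to Chouk and van Zuijlen [CvZ] for $d=2$ and to Hsu and Labbé [HsL1] for $d=3$. Hsu and Labbé conjectured Poisson statistics and a deterministic shape for the eigenfunctions. Both were known only for $d=1$, by Dumaz and Labbé [DL].
- König, Perkowski and van Zuijlen [KPvZ] proved for $d=2$ that the logarithm of the total mass is asymptotic to a constant times $t\log t$. Ghosal and Yi [GY] studied the fractal geometry of the peaks for $d=2,3$. Concentration on one island was known for lattice models, for example [KLMS, BKS].
- Ueki [Ue] proved pure point spectrum with exponentially decaying eigenfunctions at low energies for $d=2$.

### New results

Write $B_L(x)=x+(-L,L)^d$, $B_L=B_L(0)$ and $D_x=B_1(x)$. For a bounded open set $U$, let $H_U$ be the Dirichlet operator and $\lambda_1(U)\ge\lambda_2(U)\ge\cdots$ its eigenvalues. The norms $\|\cdot\|$ and $\|\cdot\|_S$ are those of $L^2(\mathbb R^d)$ and $L^2(S)$.

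Let $Q$ be the positive radial $H^1$ solution of $\Delta Q+Q^3=Q$. Put
$$\gamma=2-\frac d2,\quad \rho=\frac12\int Q^4,\quad \alpha_L=\Big(\frac{d\log L}{\rho}\Big)^{1/\gamma},\quad b_L=\frac{\alpha_L^{1-\gamma}}{\gamma\rho},\quad R_t=\frac{t\,b_t}{\sqrt{\alpha_t}}.$$
Thus $R_t=t/\sqrt{2\rho\log t}$ for $d=2$, and $R_t=2t/\rho$ for $d=3$. Define $a_L$ by $\mathbb P(\lambda_1(B_L)\le a_L)=\exp(-2^d)$.

**Theorem 1 (one island).** Let $u_0\in L^2$ be nonnegative, nonzero and compactly supported. Let $u$ be the solution started from $u_0$, and $M(t)=\int u(t,x)\,dx$. There are random points $Z_t$ such that, as $t\to\infty$,
$$\int_{\mathbb R^d}\Big|\frac{u(t,x)}{M(t)}-\frac{\alpha_t^{d/2}\,Q(\sqrt{\alpha_t}\,(x-Z_t))}{\|Q\|_1}\Big|\,dx\longrightarrow0\quad\text{in probability},$$
and
$$\Big(\frac{Z_t}{R_t},\ \frac{\log M(t)-t\,a_{R_t}}{t\,b_t}\Big)\Longrightarrow(X,Y).$$
Here $X$ and $Y$ are independent, $X$ has density $e^{-|x|}/\kappa_d$, and $\mathbb P(Y\le y)=\exp(-\kappa_de^{-y})$, with $\kappa_2=2\pi$ and $\kappa_3=8\pi$.

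**Theorem 2 (extreme eigenvalues).** Let $\psi_k$ be the $k$-th normalised eigenfunction of $H_{B_L}$, and $\zeta_k$ a point where $|\psi_k|$ is maximal. Then $a_L\sim\alpha_L$, and the points
$$\Big(\frac{\zeta_k}{L},\ \frac{\lambda_k(B_L)-a_L}{b_L}\Big),\qquad k\ge1,$$
converge in law on $[-1,1]^d\times(-\infty,\infty]$ to a Poisson process of intensity $dx\,e^{-y}dy$. For each fixed $k$, in probability,
$$\alpha_L^{-d/4}|\psi_k|\Big(\zeta_k+\frac{\cdot}{\sqrt{\alpha_L}}\Big)\to\frac Q{\|Q\|}\ \text{ in }L^1\cap L^\infty,\qquad \alpha_L^{-1}\xi\Big(\zeta_k+\frac{\cdot}{\sqrt{\alpha_L}}\Big)\to Q^2\ \text{ in }H^{-2}_{\rm loc}.$$

**Theorem 3 (Anderson localisation).** There is a deterministic $E_0$ such that almost surely $H$ has pure point spectrum in $[E_0,\infty)$, and each corresponding eigenfunction satisfies $\|\psi\|_{D_x}\le C_\psi e^{-|x|/10}$. Moreover, there are finite random constants $C_x$ such that
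$$\sup_{t\in\mathbb R}\big\|1_{D_y}e^{itH}1_{[E_0,\infty)}(H)1_{D_x}\big\|\le C_xe^{-\sqrt{|y|}},\qquad x,y\in\mathbb Z^d.$$

To our knowledge, Theorems 1 and 2 are new in both dimensions. Theorem 3 is new for $d=3$, and for $d=2$ it adds dynamical localisation to Ueki's theorem.

Theorem 2 proves the two conjectures of [HsL1] with one amendment: the centring is a quantile, not the explicit sequence proposed there. For $d=2$ the scale $b_L$ is constant, so a correct centring must depend on the finite part of $c_\varepsilon$. We do not compute the lower-order terms of $a_L$.

### Method

The proofs rest on four observations.

1. Gaussian isoperimetry reduces all tail estimates to a deterministic Sobolev inequality.
2. The principal eigenvalue is convex in the noise. Ehrhard's inequality therefore allows us to differentiate its logarithmic tail asymptotics, which gives the Gumbel law without computing a prefactor.
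3. The operator $\cosh(s\sqrt H)$ has range $s$, whatever the potential. This replaces resolvent identities and gives the sharp decay rate of eigenfunctions.
4. A logarithmic gradient estimate in the style of Moser gives the matching lower bound.

The comparison with independent cells follows [BK], and the selection of the island follows [KLMS, BKS]. The spectral use of finite propagation speed goes back to [CGT]; see [Za] for the wave equation with white noise. Section 7 adapts [vDK, GdB]; see [FLM] for smooth Gaussian potentials.

## 2. Preliminaries

The mollifier is smooth, even, nonnegative and compactly supported. We use four known results.

**(I) Local structure.** There is a deterministic sequence $\varepsilon_n\to0$ with the following property. Put $V_n=\xi_{\varepsilon_n}-c_{\varepsilon_n}$. Almost surely, for each cube $D$ there are smooth functions $W_n$ and vector fields $J_n$, measurable in $\xi$, which converge uniformly on $\bar D$ and satisfy
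$$e^{2W_n}\big(V_n+\Delta W_n+|\nabla W_n|^2\big)=\operatorname{div}J_n\quad\text{in }D.$$

For $d=2$, take $W_n=-Y_{\varepsilon_n}$ in [HL15, Lemma 1.1, Corollary 1.2, Proposition 1.3]. For $d=3$, use the "construction assumption" of [MvZ], which is verified there for white noise. Both sources give uniform convergence of $W_n$, and convergence of the left side in $\mathcal C^{-1+\delta}$ near $\bar D$ for some $\delta>0$. Cutting off and applying $\nabla\Delta^{-1}$ gives $J_n$.

**(II) The whole space** [HL15, HL18, HsL2]. The operator $H$ is self-adjoint, with spectrum $\mathbb R$. Each compactly supported $f\in L^2$ lies in the domain of $e^{tH}$, and $e^{tH}f$ is the limit in probability of the mollified solutions started from $f$.

**(III) The sharp Sobolev inequality** [Li, Kw]. Let $\sigma=\|Q\|_4^2=\sqrt{2\rho}$. For $a>0$ and $v\in H^1(\mathbb R^d)$,
$$\|\nabla v\|^2+a\|v\|^2\ge\sigma a^{\gamma/2}\|v\|_4^2 .$$
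For $a=1$, any sequence of nonnegative unit vectors for which the ratio of the two sides tends to $1$ converges in $H^1$, after translations, to $Q/\|Q\|$.

**(IV) Gaussian inequalities** [Bo, Eh]. Let $\Phi$ be the standard normal distribution function and $\mathbb P(A)\ge1/2$. Then
$$\mathbb P\big(A+\{h:\|h\|\le s\}\big)\ge\Phi(s),\qquad \mathbb P(A+h)\ge\Phi(-\|h\|).$$
If $F$ is a measurable convex function of $\xi$, then $y\mapsto\Phi^{-1}(\mathbb P(F\le y))$ is concave (Ehrhard's inequality).

We write $n=\infty$, or omit $n$, for limits. Let $U\subset D$ be open. By (I) and integration by parts, the form of $H_{n,U}=\Delta+V_n$ is
$$q_n(e^{W_n}v)=-\int e^{2W_n}|\nabla v|^2-2\int v\,J_n\cdot\nabla v,\qquad v\in H^1_0(U).\tag{2.1}$$
These forms converge in norm on $H^1_0(U)$. So $H_{n,U}\to H_U$ in the norm resolvent sense, simultaneously for all $U$. The limit has form (2.1) with $n=\infty$, on the domain $e^WH_0^1(U)$. The following properties follow.

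**(P1)** The forms are local. Eigenvalues increase with $U$. The semigroups preserve positivity and increase with $U$. The law is translation invariant, and operators on disjoint cubes are independent.

**(P2)** If $\xi'$ satisfies (I) and $h\in L^2$, the limiting form for $\xi'+h$ is $q'(u)+\int hu^2$, where $q'$ is the form for $\xi'$. This holds because $H^1\subset L^4$.

**(P3)** For a smooth partition $\sum\chi_j^2=1$,
$$q(u)=\sum_jq(\chi_ju)+\sum_j\int|\nabla\chi_j|^2u^2.\tag{2.2}$$
As in [GK], take a periodic partition subordinate to $(D_x)_{x\in\mathbb Z^d}$. Let $N(U)$ be the number of nonnegative eigenvalues of $H_U$. The min-max principle gives a constant $C_0$ such that
$$\lambda_1(U)\le C_0+\max_{D_x\cap U\ne\emptyset}\lambda_1(D_x),\qquad N(U)\le\sum_{D_x\cap U\neq\emptyset}\#\{k:\lambda_k(D_x)\ge-C_0\}.\tag{2.3}$$
The same holds for finite $n$.

**(P4)** For a cube $U$, write $\xi=\xi^\perp+g|U|^{-1/2}1_U$, with $g$ standard normal and independent of $\xi^\perp$. By (P2), $\lambda_k(U)$ equals a function of $\xi^\perp$ plus $g|U|^{-1/2}$. So it has a smooth positive density, bounded by $|U|^{1/2}$.

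## 3. Estimates in a fixed cube

Fix a cube $D$. Convergent sequences of continuous functions on $\bar D$ form a separable Banach space. By tightness, there is a compact set $A$ of noises with $\mathbb P(A)\ge1/2$ on which:

- (I) holds, and all $(W_n,J_n)$, $n\le\infty$, lie in one compact set of continuous functions on $\bar D$;
- the noise is bounded in $\mathcal C^{-7/4}$ near $\bar D$.

By (IV), outside an event of probability at most $e^{-s^2/2}$,
$$\xi=\xi'+h\quad\text{with }\xi'\in A,\ \|h\|\le s.\tag{3.1}$$

**Lemma 3.1.** As $a\to\infty$, the following holds uniformly in $\xi'\in A$ and $n\le\infty$. There is a function $w=1+o(1)$ such that $u\mapsto\tilde u=wu$ maps the form domain on $D$ onto $H_0^1(D)$, and
$$a\|u\|^2-q_n'(u)=(1+o(1))\big(\|\nabla\tilde u\|^2+a\|\tilde u\|^2\big)\ge(1-o(1))\,\sigma a^{\gamma/2}\|u\|_4^2.\tag{3.2}$$

*Proof.* Write $u=e^{W_n}v$. The second term of (2.1) is $O(a^{-1/2})\int(|\nabla v|^2+av^2)$. By compactness, $W_n$ is uniformly within $\eta$ of a member $\tilde W$ of a finite family of smooth functions. Put $\tilde u=e^{\tilde W}v$, so that $\nabla\tilde u=e^{\tilde W}(\nabla v+v\nabla\tilde W)$. The equality in (3.2) then holds with relative error $O(\eta)+O_\eta(a^{-1/2})$. Let $\eta\to0$ slowly and apply (III). ∎

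Put $Q_{a,z}=a^{d/4}Q(\sqrt a(\cdot-z))/\|Q\|$, and fix a metric for $H^{-2}_{\rm loc}$. Call $u$ *$(a,\eta)$-shaped at $z$* if $\|u-Q_{a,z}\|\le\eta$ and $a^{-1}\xi(z+\cdot/\sqrt a)$ is within $\eta$ of $Q^2$.

**Proposition 3.2.**

**(a)** As $a\to\infty$, $\mathbb P(\lambda_1(D)>a)=\exp(-(\rho+o(1))a^\gamma)$. The upper bound also holds for $\sup_n\lambda_1(H_{n,D})$.

**(b)** $\mathbb P(\lambda_2(D)>a)\le\exp(-(2\rho+o(1))a^\gamma)$.

**(c)** For each $\eta>0$ there is $\delta>0$ such that, for large $a$, the following holds outside an event of probability $\exp(-(1+\delta)\rho a^\gamma)$. Every nonnegative unit vector $u$ in the form domain on $D$ with $q(u)\ge(1-\delta)a$ is $(a,\eta)$-shaped at some point.

**(d)** $\mathbb E\,N(B_L)\le CL^d$ for $L\ge1$.

**(e)** Let $\eta\in(0,1/4)$ and $s\ge1$. Outside an event of probability $e^{-s^2/2}$, there are $f_n\in C_c^\infty(B_{1+3\eta})$ with $0\le f_n\le1$, $f_n\ge1-\eta$ on $B_{1+2\eta}$, and $-q_n(f_n)\le C_\eta s$.

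*Proof.* Suppose $\xi=\xi'+h$ with $\xi'\in A$. By (P2), (3.2) and Cauchy–Schwarz,
$$q(u)>a\|u\|^2\quad\Longrightarrow\quad\|h\|_{\{u\ne0\}}\ge(1-o(1))\,\sigma a^{\gamma/2}.\tag{3.3}$$

(a) The upper bound follows from (3.1) and (3.3). It is uniform in $n$ because mollification does not increase $\|h\|$.

For the lower bound, let $z$ be the centre of $D$. Let $\tilde u$ be $Q_{a,z}$ times a cutoff, and $h=(1+\eta)aQ^2(\sqrt a(\cdot-z))$. The equation for $Q$ and (3.2) give
$$\int hu^2=(1+\eta+o(1))\big(a\|u\|^2-q'(u)\big).$$
Hence $\lambda_1(D)>a$ on $A+h$ for large $a$. Apply (IV), with $\|h\|^2=2(1+\eta)^2\rho a^\gamma$.

(b) If $\lambda_2(D)>a$, the form $q^a=q-a\|\cdot\|^2$ is positive definite on a plane. On the unit circle of this plane, $q^a(u^+)-q^a(u^-)$ is continuous and odd, so it vanishes at some $u$. By locality, $q^a(u^+)=q^a(u^-)=q^a(u)/2>0$. Applying (3.3) to $u^+$ and $u^-$ gives $\|h\|^2\ge(2-o(1))\sigma^2a^\gamma$. Now use (3.1).

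(c) By (3.1), it suffices to consider sequences with $a\to\infty$, $\delta\to0$, $\|h\|^2\le(1+\delta)\sigma^2a^\gamma$ and $q(u)\ge(1-\delta)a$, and to show that $u$ is $(a,o(1))$-shaped. Along such a sequence,
$$(1-o(1))\sigma a^{\gamma/2}\|u\|_4^2\le(1-\delta)a-q'(u)\le\int hu^2\le(1+o(1))\sigma a^{\gamma/2}\|u\|_4^2 .$$
So both (III) and Cauchy–Schwarz are asymptotically saturated. The first gives points $z$ with $a^{-d/4}\tilde u(z+\cdot/\sqrt a)\to Q/\|Q\|$ in $H^1$. The second then gives $a^{-1}h(z+\cdot/\sqrt a)\to Q^2$ in $L^2$. Finally, $a^{-1}\xi'(z+\cdot/\sqrt a)$ is $O(a^{-1/8})$ locally in $\mathcal C^{-7/4}$.

(d) Take $D=D_0$ and $a=C(1+\|h\|)^{2/\gamma}$ with $C$ large. Then (3.2) gives $a\|u\|^2-q(u)\ge\frac14\|\nabla\tilde u\|^2$. By Weyl's bound for the Laplacian, at most $Ca^{d/2}$ eigenvalues of $H_D$ are $\ge-C_0$. This number has finite mean by (3.1). Apply (2.3).

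(e) Take $D=B_2$. Choose $\tilde W$ within $\eta/4$ of $W_n$ from a finite smooth family. Put $f_n=e^{-\eta/4}\chi\,e^{W_n-\tilde W}$, where $\chi$ is a cutoff supported in $B_{1+3\eta}$ and equal to $1$ on $B_{1+2\eta}$. By (2.1), $|q_n'(f_n)|\le C_\eta$. The potential $h$ contributes at most $Cs$. ∎

## 4. Finite propagation speed

Put $T_U(s)=\cosh(s\sqrt{H_U})$ for $s\ge0$. The function $\lambda\mapsto\cosh(s\sqrt\lambda)$ is entire, and $\|T_U(s)\|\le\cosh\big(s\sqrt{\lambda_1(U)^+}\big)$.

The function $T_U(s)f$ is supported within distance $s$ of $\operatorname{supp}f$. Moreover, for $f\in L^2(U)$,
$$T_U(s)f=T_{U'}(s)f\quad\text{if }U\subset U'\text{ and }\operatorname{dist}(\operatorname{supp}f,U'\setminus U)>s.\tag{4.1}$$
For finite $n$, these statements express finite propagation speed for $\partial_s^2y=(\Delta+V_n)y$. They pass to the limit by resolvent convergence.

**Lemma 4.1.** Almost surely, $\lambda_1(B_L)\le C\log^2L$ for large $L$. For compactly supported $f\in L^2$, all large $L$ and all $t>0$,
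$$\|e^{tH}f-e^{tH_{B_L}}f\|_{L^1\cap L^2}\le C\|f\|\sum_{k\ge0}(2^kL)^{d/2}\exp\Big(Ct\log^2(2^kL)-\frac{4^kL^2}{32t}\Big).\tag{4.2}$$
If $U_L\supset B_L$ are cubes, then $g(H_{U_L})\to g(H)$ weakly for bounded continuous $g$. Finally, (4.1) also holds for $U'=\mathbb R^d$, with $T(s)=\cosh(s\sqrt H)$.

*Proof.* Proposition 3.2(a), (2.3) and Borel–Cantelli give the eigenvalue bound, uniformly in $n\le\infty$. Now use
$$e^{t\lambda}=\int_{\mathbb R}\cosh(s\sqrt\lambda)\,\frac{e^{-s^2/4t}}{\sqrt{4\pi t}}\,ds,\qquad |s|\sqrt{\lambda^+}\le2t\lambda^++\frac{s^2}{8t}.$$
By (4.1), the range $|s|\le L/2$ contributes equally for $B_L$ and $B_{2L}$. Hence
$$\|e^{tH_{n,B_{2L}}}f-e^{tH_{n,B_L}}f\|\le C\|f\|\exp\big(Ct\log^2L-L^2/(32t)\big).$$
So the Dirichlet solutions converge as $L\to\infty$, uniformly in $n\le\infty$. For finite $n$, the limit is the mollified solution, by the Feynman–Kac formula. By (II), the limit for $n=\infty$ is $e^{tH}f$. Summing over dyadic scales gives (4.2). This argument also shows that the constants $c_{\varepsilon_n}$ in (I) and (II) differ by a convergent sequence, so we may take them equal.

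By domain monotonicity, $\langle f,e^{tH_{U_L}}f\rangle\to\langle f,e^{tH}f\rangle$ for all $t\ge0$. By the continuity theorem for Laplace transforms, the spectral measures of $f$ converge weakly. The function $\cosh(s\sqrt\lambda)$ is uniformly integrable for these measures. Polarisation gives the last two claims. ∎

A *generalised eigenfunction* on $\mathbb R^d$ with eigenvalue $E$ is a function $\psi\in L^2_{\rm loc}$ such that
$$\langle\psi,T(s)f\rangle=\cosh(s\sqrt E)\,\langle\psi,f\rangle$$
for all rational $s>0$ and compactly supported $f\in L^2$. Eigenfunctions of $H$ have this property.

**Lemma 4.2.** Let $\psi$ be an eigenfunction of $H_V$ with $V$ bounded, or a generalised eigenfunction with $V=\mathbb R^d$. Suppose its eigenvalue is $E\ge1$.

**(a)** Let $S\subset V$ be bounded and $S^s=\{x\in V:\operatorname{dist}(x,S)<s\}$. Then
$$\|\psi\|_S\le2\exp\Big(-s\big(\sqrt E-\sqrt{\lambda_1(S^s)^+}\big)\Big)\|\psi\|_{S^s}.\tag{4.3}$$

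**(b)** Let $U\subset V$ be a cube and $\partial_2U=\{x\in U:\operatorname{dist}(x,U^c)\le2\}$. Let $P$ be the spectral projection of $H_U$ onto $(E-\delta,E+\delta)$, where $0<\delta\le1$. Then
$$\|(1-P)1_U\psi\|\le6\,\delta^{-1}e^{\sqrt{\lambda_1(U)^+}}\,\|\psi\|_{\partial_2U}.\tag{4.4}$$

*Proof.* (a) Put $f=1_S\psi$. For rational $s'<s$, (4.1) gives $\cosh(s'\sqrt E)\|f\|^2=\langle\psi,T_{S^s}(s')f\rangle$. Bound the right side by the operator norm and let $s'\uparrow s$.

(b) Put $\tau=\cosh\sqrt{\lambda_1(U)^+}$, $\beta=\cosh\sqrt E$ and $g=(T_U(1)-\beta)1_U\psi$. By (4.1), $g$ vanishes at distance greater than $1$ from $U^c$. Elsewhere it depends only on the values of $\psi$ in $\partial_2U$. So $\|g\|\le(\tau+\beta)\|\psi\|_{\partial_2U}$.

If $\beta>2\tau$, use $\|g\|\ge(\beta-\tau)\|\psi\|_U$. If $\beta\le2\tau$, use the spectral theorem and the bound $|\cosh\sqrt\lambda-\beta|\ge\delta/2$, valid for all real $\lambda$ with $|\lambda-E|\ge\delta$. ∎

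## 5. The top of the spectrum in a large box

We write "whp" for "with probability tending to one". A quantity is *negligible* if it is $O(L^{-p})$ for every $p$. Put
$$\alpha=\alpha_L,\qquad b=b_L,\qquad \ell=\lceil(\log L)^{20}\rceil,\qquad r=(\log L)^4.$$
Note that $c\log L\le\alpha\le C\log^2L$ and $b\ge c>0$.

The *cells* are the cubes $K_i=\ell i+(0,\ell)^d$, $i\in\mathbb Z^d$, that meet $B_L$. The variables $\mu_i=\lambda_1(K_i)$ are i.i.d. Let $\varphi_i\ge0$ be a normalised principal eigenfunction of $K_i$, and let $G(y)=\mathbb P(\mu_i>y)$. By (2.3) and Proposition 3.2(a),
$$G(s\alpha)=L^{-ds^\gamma+o(1)}\qquad\text{for each }s>0.\tag{5.1}$$

### 5.1 Regularity of the tail

**Lemma 5.1.** Locally uniformly in $s>0$, we have $-(\log G)'(s\alpha)=(s^{\gamma-1}+o(1))/b$.

*Proof.* For finite $n$, the principal eigenvalue is a supremum of affine functions of $\xi$, hence convex. Apply Ehrhard's inequality and let $n\to\infty$, using (P4). This shows that the smooth function $g=\Phi^{-1}(1-G)$ is concave.

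By (5.1), $g(s\alpha)/(\sigma\alpha^{\gamma/2})\to s^{\gamma/2}$. When concave functions converge pointwise to a $C^1$ function, their derivatives converge locally uniformly. So $g'(s\alpha)\sim\frac\gamma2\sigma(s\alpha)^{\gamma/2-1}$. At the point $s\alpha$ we obtain
$$-\frac{G'}G=\frac{\Phi'(g)}{1-\Phi(g)}\,g'\sim gg'\sim\gamma\rho\,(s\alpha)^{\gamma-1}.\qquad∎$$

Let $R=R(L)$ be deterministic, with $L(\log L)^{-3}\le R\le L$. Define $\theta$ and $\hat a$ by
$$G(\theta)=(\ell/L)^d(\log L)^{10},\qquad G(\hat a)=(\ell/R)^d.$$
Both are asymptotic to $\alpha$, by (5.1). Lemma 5.1 gives
$$G(\hat a+yb)\sim e^{-y}(\ell/R)^d\quad(y\in\mathbb R),\qquad(\hat a-\theta)/b\to\infty.\tag{5.2}$$
Call a cell *high* if $\mu_i>\theta$. Call a site $x\in\mathbb Z^d$ *warm* if $\lambda_1(D_x)>\sqrt\alpha$.

### 5.2 The typical environment

**Lemma 5.2.** Whp the following statements hold, with deterministic $o(1)$ terms.

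1. There are at most $(\log L)^{11}$ high cells, and $\lambda_1(B_{2L})\le(1+o(1))\alpha$.
2. Distinct high cells satisfy $|\mu_i-\mu_j|>3/L$.
3. No high cell meets $\partial B_L$ or $\partial B_R$. Every $D_x$, $x\in\mathbb Z^d$, within distance $2r$ of the boundary of a cell satisfies $\lambda_1(D_x)\le\theta$.
4. Every ball of radius $2\ell^3$ centred at a site of $B_{2L}$ contains at most $\ell$ warm sites.
5. Each high cell satisfies $\lambda_2(K_i)\le3\alpha/4$. The function $\varphi_i$ is $(\alpha,o(1))$-shaped at $z_i:=\int x\varphi_i^2\,dx$, and $\alpha^{d/4}\|\varphi_i-Q_{\alpha,z_i}\|_1=o(1)$.

*Proof.* (1) Use Markov's inequality, Proposition 3.2(a) and (2.3).

(2) On $[\theta,3\alpha]$ the density of $\mu_i$ is at most $CG(\theta)$, by Lemma 5.1. So the expected number of offending pairs below $2\alpha$ is $O((\log L)^{20}/L)$.

(3) The expected number of high cells meeting the two boundaries is $O((L/\ell)^{d-1}G(\theta))=o(1)$. A cell contains $\lfloor\ell/2\rfloor^d$ disjoint translates of $D_0$, so independence gives
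$$\mathbb P(\lambda_1(D_0)>\theta)\le C\ell^{-d}G(\theta)=CL^{-d}(\log L)^{10}.$$
There are $O(L^dr/\ell)$ relevant sites, so a union bound applies.

(4) A site is warm with probability $p\le\exp(-c\sqrt{\log L})$. Among any $\ell$ sites, at least $\ell/2^d$ have pairwise disjoint cubes $D_x$. The failure probability is therefore at most $CL^d(C\ell^{3d}p)^{\ell/2^d}=o(1)$.

(5) We have $2(2/3)^\gamma>1$. So Proposition 3.2 and union bounds show that whp, for all sites $x,y\in B_{2L}$:

- if $2\le|x-y|_\infty\le2\ell$, then $\min(\lambda_1(D_x),\lambda_1(D_y))\le2\alpha/3$;
- $\lambda_2(B_5(x))\le2\alpha/3$;
- the conclusion of Proposition 3.2(c) holds in $B_5(x)$, for $a=\alpha$ and any fixed $\eta$.

By (2.3), a high cell $K_i$ meets some $D_x$ with $\lambda_1(D_x)>2\alpha/3$. Take a smooth nonnegative partition $\chi_1^2+\chi_2^2=1$, with $\chi_1$ supported in $B_5(x)$ and equal to $1$ on $B_3(x)$. By (2.2), (2.3) and the first item above, every $u$ in the form domain on $K_i$ satisfies
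$$q(u)\le q(\chi_1u)+\tfrac23\alpha\|\chi_2u\|^2+C\|u\|^2.$$
Restrict to those $u$ for which $\chi_1u$ is orthogonal to the principal eigenfunction of $B_5(x)$. This gives $\lambda_2(K_i)\le2\alpha/3+C$.

Next take $u=\varphi_i$ and use (1). We get $\|\chi_2\varphi_i\|=o(1)$ and $q(\chi_1\varphi_i)\ge(1-o(1))\alpha$. So $\varphi_i$ is $(\alpha,o(1))$-shaped at some point $z$.

Choose a constant $s_0$ such that $\|\varphi_i\|^2_U\le1/10$, where $U=K_i\cap\{|x-z|>s_0/\sqrt\alpha\}$. Every unit vector $u$ supported in $U$ has $\langle u,\varphi_i\rangle^2\le1/10$. Hence $\lambda_1(U)\le\frac1{10}\mu_i+\frac9{10}\cdot\frac34\alpha\le\frac45\alpha$. By (4.3),
$$\|\varphi_i\|_{\{|x-z|>(s_0+s)/\sqrt\alpha\}}\le2e^{-s/10}\qquad(s>0).$$
This tail bound upgrades the $L^2$ approximation to the $L^1$ approximation. It also shows that $|z_i-z|=o(\alpha^{-1/2})$. ∎

From now on we work on this event. Put $\theta'=\theta+C_0+1$.

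### 5.3 Eigenfunctions

**Proposition 5.3.** Let $V$ be $B_L$ or $B_R$. For each normalised eigenfunction $\psi$ of $H_V$ with eigenvalue $E\ge\theta'$, there is a high cell $K_i\subset V$ such that $|E-\mu_i|\le1/L$ and, up to sign, $\|\psi-\varphi_i\|$ is negligible. Orthogonal eigenfunctions correspond to different cells. Every cell in $V$ with $\mu_i\ge\theta'+1$ occurs. Moreover, uniformly in $\psi$ and $x\in\mathbb Z^d$,
$$\|\psi\|_{D_x}\le\exp\Big(-(1-o(1))\sqrt\alpha\,\big(|x-z_i|-3\ell^3\big)\Big).\tag{5.3}$$

*Proof.* Let $\Gamma$ consist of the points of $V$ that lie in no high cell, together with the layers $\partial_2K_j$ of the high cells in $V$. By Lemma 5.2(3), every $D_x$ meeting $\Gamma^r$ has $\lambda_1(D_x)\le\theta$. So $\lambda_1(\Gamma^r)\le\theta'-1$, and (4.3) gives
$$\|\psi\|_S\le2e^{-r/(3\sqrt\alpha)}\|\psi\|_{S^r}\qquad(S\subset\Gamma).\tag{5.4}$$
The prefactor is negligible. The same argument applies to $\varphi_j$ in $K_j$ when $\mu_j\ge\theta'$.

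*The correspondence.* Apply (4.4) in each high cell, with $\delta=1/L$. Its prefactor is at most $L^C$. So, up to a negligible error, $\psi$ is the sum over high cells of its projections onto the cell eigenvalues within $1/L$ of $E$. By Lemma 5.2(2) and (5), there is at most one such eigenvalue in total, and it is some $\mu_i$. There is at least one, because $\|\psi\|=1$. This proves the first two claims.

Conversely, let $K_i\subset V$ and $\mu_i\ge\theta'+1$. By (4.1),
$$\big(T_V(1)-\cosh\sqrt{\mu_i}\big)\varphi_i=\big(T_V(1)-T_{K_i}(1)\big)1_{\partial_2K_i}\varphi_i,$$
and the right side has negligible norm. So $H_V$ has an eigenvalue at negligible distance from $\mu_i$. By Lemma 5.2(2), it corresponds to $K_i$.

*Decay.* Put $F(x)=\|\psi\|_{D_x}$ for $x\in\mathbb Z^d$. If no warm site lies within $2r$ of $x$, then (2.3) and (4.3) give
$$F(x)\le e^{-(1-o(1))r\sqrt\alpha}\max_{|y-x|\le r+4}F(y).\tag{5.5}$$
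If $D_x\cap K_i=\emptyset$, then
$$F(x)\le\tfrac12\max_{|y-x|\le3\ell}F(y).\tag{5.6}$$
Indeed, for each high cell $K_j$ meeting $D_x$, (4.4) applies with $P=0$ and gives $\|\psi\|_{K_j}\le L^C\|\psi\|_{\partial_2K_j}$. Now use (5.4) with $S=\Gamma\cap\{|y-x|\le2\ell\}$.

Start from a site $x$ with $F(x)>0$. Move repeatedly to a maximiser in (5.5) when that inequality applies, and to a maximiser in (5.6) otherwise. Each step at least doubles $F$, and $F\le1$. So the chain reaches a site whose cube meets $K_i$. Stop it there.

Cut the chain into stretches, each ending when it first reaches distance $\ell^3$ from its own starting point. There are at least $(|x-z_i|-3\ell^3)/(\ell^3+3\ell)$ complete stretches.

A step of type (5.6) stays within $4\ell$ of a warm site. By Lemma 5.2(4), within one stretch such steps cover a set of distances from the starting point of measure at most $8\ell^2$. So each complete stretch contains at least $(\ell^3-8\ell^2)/(r+4)$ steps of type (5.5). Multiplying the inequalities gives (5.3). ∎

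### 5.4 Proof of Theorem 2

By independence and (5.2), the points
$$\big(z_i/R,\ (\mu_i-\hat a)/b\big),$$
indexed by the high cells in $B_R$, converge to a Poisson process of intensity $dx\,e^{-y}dy$. Proposition 5.3 transfers this convergence to the eigenvalues of $H_{B_R}$. In particular, $\mathbb P(\lambda_1(B_R)\le\hat a+yb)\to\exp(-2^de^{-y})$, so
$$a_R=\hat a+o(b).\tag{5.7}$$

Now take $R=L$. Together with Lemma 5.2(5), this proves the theorem with $z_i$ in place of $\zeta_k$, and with convergence in $L^1\cap L^2$. It remains to prove uniform convergence. This will also give $|\zeta_k-z_i|=o(\alpha^{-1/2})$, because $Q$ has a unique maximum at $0$.

Whp, the decomposition (3.1) holds with $s=2\sigma\alpha^{\gamma/2}$ for every cube $B_2(x)$ centred at a site of $B_{2L}$. In such a cube write $\psi_k=e^Wv$. After rescaling space by $\sqrt\alpha$, the function $v$ is a weak solution, in the rescaled $B_2(x)\cap B_L$, of
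$$\operatorname{div}\big(e^{2W}\nabla v+\alpha^{-1/2}Jv\big)-\alpha^{-1/2}J\cdot\nabla v+\alpha^{-1}e^{2W}(h-\lambda_k)v=0.$$
It vanishes on the rescaled $\partial B_L$. Here $W$, $J$ and $\lambda_k/\alpha$ are uniformly bounded, and the rescaled $h/\alpha$ is bounded in $L^2$.

Since $2>d/2$, the De Giorgi–Nash–Moser estimates [LU, Chapter III, §§13–14] bound a Hölder norm of $v$ on unit balls, up to the boundary, by its local $L^2$ norm. The functions $W$ are equicontinuous. So the rescaled eigenfunctions are uniformly equicontinuous, and their $L^2$ convergence is uniform. ∎

## 6. Proof of Theorem 1

We first show that the rate $\sqrt\alpha$ in (5.3) is attained.

**Lemma 6.1.** Fix a small $\eta>0$ and put $\lambda=(1+\eta)\alpha$. Whp, every high cell with $z_i\in B_{L/2}$ satisfies
$$\big\langle(\lambda-H_{B_L})^{-1}u_0,\varphi_i\big\rangle\ge\exp\Big(-(1+C\eta)\sqrt\alpha\,|z_i|-(\log L)^3\Big),$$
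where $C$ depends only on $d$.

*Proof.* Whp, the functions of Proposition 3.2(e) exist around every point of $\eta\mathbb Z^d\cap B_L$, with $s=C\sqrt{\log L}=o(\alpha)$. Fix such a realisation. For large $n$, the function $p_n=(\lambda-H_{n,B_L})^{-1}u_0$ is continuous and positive in $B_L$. It converges in $L^2$ to $p=(\lambda-H_{B_L})^{-1}u_0$.

Let $f_n$ be the function around $x\in\eta\mathbb Z^d\cap B_{3L/4}$. Testing $(\lambda-\Delta-V_n)p_n\ge0$ against $f_n^2/p_n$ gives
$$\int|f_n\nabla\log p_n-\nabla f_n|^2\le\lambda\|f_n\|^2-q_n(f_n).$$
So on $B_{1+2\eta}(x)$ the function $g=\log(p_n/f_n)$ satisfies
$$|g-\log p_n|\le1,\qquad\int_{B_{1+2\eta}(x)}|\nabla g|^2\le(1+C\eta)\,2^d\alpha.\tag{6.1}$$

For $y\in B_{L/2}$, let $m(y)$ be the average of $\log p_n$ over $D_y$. If $|y-y'|\le\eta$, all the cubes $D_{y''}$ with $y''\in[y,y']$ lie in one set $B_{1+2\eta}(x)$. They have volume $2^d$, so (6.1) and Cauchy–Schwarz give
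$$|m(y)-m(y')|\le2+(1+C\eta)\sqrt\alpha\,|y-y'|.$$
Sum along a segment in steps of length $\eta$. Since $\alpha\to\infty$, we obtain for all $y,y'\in B_{L/2}$
$$|m(y)-m(y')|\le(1+C\eta)\sqrt\alpha\,(|y-y'|+1).\tag{6.2}$$
By (6.1) and the Poincaré inequality, every $S\subset D_y$ of positive measure satisfies
$$\Big|\frac1{|S|}\int_S\log p_n-m(y)\Big|\le C\sqrt{\alpha/|S|}.\tag{6.3}$$

Fix a cube $D$ containing $\operatorname{supp}u_0$. Then $p\ge(\lambda-H_D)^{-1}u_0$, and $\lambda(\lambda-H_D)^{-1}u_0\to u_0$ in $L^2$ as $\lambda\to\infty$. So there are deterministic $x_0$ and $c>0$ such that whp $|\{p>c/\lambda\}\cap D_{x_0}|>c$. The same holds for $p_n$ when $n$ is large. By (6.3), $m(x_0)\ge-C\sqrt\alpha$.

By Lemma 5.2(5), $\varphi_i\ge1$ on a set $S\subset D_{z_i}$ of measure at least $c\alpha^{-d/2}$. Jensen's inequality and (6.3) give
$$\log\langle p_n,\varphi_i\rangle\ge m(z_i)-C\alpha^{1/2+d/4}.$$
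Combine this with (6.2), note that $\alpha^{1/2+d/4}=o((\log L)^3)$, and let $n\to\infty$. ∎

*Proof of Theorem 1.* Take $L=t(\log t)^2$ and $R=R_t$. Then $R$ lies in the range allowed in Section 5, and
$$\alpha\sim\alpha_t,\qquad b\sim b_t,\qquad R\sqrt\alpha\sim tb\ge ct.$$
Put $u_L(s)=e^{sH_{B_L}}u_0$. By (4.2), $\|u(t)-u_L(t)\|_1\to0$ almost surely. Below, $o_{\mathbb P}(1)$ denotes terms that tend to zero in probability.

**Step 1: selecting the island.** For high cells put
$$x_i=z_i/R,\qquad y_i=(\mu_i-\hat a)/b,\qquad\Psi_i=y_i-|x_i|.$$
By (5.2), the points $(x_i,y_i)$ converge on $\mathbb R^d\times(-\infty,\infty]$ to a Poisson process of intensity $dx\,e^{-y}dy$.

Lemma 5.1 gives $G(\hat a+yb)\le e^{-y/2}(\ell/R)^d$ whenever $y\ge0$ and $\hat a+yb\le1.1\alpha$. Whp no $\mu_i$ exceeds $1.1\alpha$. So, for each $\Lambda>1$,
$$\mathbb P\big(\exists i:\ |x_i|>\Lambda,\ y_i>|x_i|/4\big)\le C\int_{|x|>\Lambda-1}e^{-|x|/8}dx+o(1).\tag{6.4}$$
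Thus distant cells do not affect the largest values of $y_i-(1-\epsilon)|x_i|$, uniformly in $0\le\epsilon\le1/2$.

Let $*$ be the index that maximises $\Psi_i$, and put $Z_t=z_*$. The map $(x,y)\mapsto(x,y-|x|)$ sends the limiting process to a Poisson process of intensity $e^{-|x|}dx\,e^{-y}dy$. By (6.4),
$$(x_*,\Psi_*)\Longrightarrow(X,Y).\tag{6.5}$$
Likewise, for any deterministic $\epsilon_t\to0$, the gap
$$\Delta_t=\Psi_*-\max_{i\neq*}\big(y_i-(1-\epsilon_t)|x_i|\big)$$
converges in law to a strictly positive random variable.

**Step 2: upper bounds.** Expand $u_L(t)=\sum_ke^{t\lambda_k}\langle\psi_k,u_0\rangle\psi_k$. Whp $\mu_*\ge\theta'+1$, so Proposition 5.3 provides an eigenfunction $\psi_*$ with $\|\psi_*-\varphi_*\|$ negligible. Write
$$u_L(t)=c_t\psi_*+w_t,\qquad w_t\perp\psi_*.$$
By (5.3), the coefficient of the eigenfunction attached to a high cell $K_i$ has absolute value at most
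$$\exp\Big(t\hat a+tb\big(y_i-(1-\epsilon_t)|x_i|+\epsilon_t\big)\Big),$$
for some deterministic $\epsilon_t\to0$. There are at most $(\log L)^{11}$ such terms. The eigenvalues below $\theta'$ contribute at most $e^{t\theta'}\|u_0\|$ in norm, and $(\theta'-\hat a)/b\to-\infty$. Therefore
$$|c_t|\le e^{t\hat a+tb(\Psi_*+o_{\mathbb P}(1))},\qquad\|w_t\|\le e^{t\hat a+tb(\Psi_*-\Delta_t+o_{\mathbb P}(1))}.\tag{6.6}$$

**Step 3: lower bound.** By domain monotonicity, $e^{sH_{B_L}}\varphi_*\ge e^{s\mu_*}\varphi_*$. So $s\mapsto e^{-s\mu_*}\langle u_L(s),\varphi_*\rangle$ is nondecreasing. Let $\lambda=(1+\eta)\alpha$. Whp $\mu_*\le\lambda_1(B_L)\le\lambda-\eta\alpha/2$. Splitting the integral at time $t$ gives
$$\big\langle(\lambda-H_{B_L})^{-1}u_0,\varphi_*\big\rangle=\int_0^\infty e^{-\lambda s}\langle u_L(s),\varphi_*\rangle\,ds\le te^{-t\mu_*}\|u_L(t)\|+Ce^{-\eta\alpha t/2}.$$
Since $x_*$ is tight and $\alpha/b\to\infty$, whp the last term is less than half the lower bound of Lemma 6.1. As $\eta$ is arbitrary,
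$$\|u_L(t)\|\ge e^{t\hat a+tb(\Psi_*-o_{\mathbb P}(1))}.\tag{6.7}$$

**Step 4: conclusion.** By (6.6) and (6.7),
$$\log|c_t|=t\hat a+tb(\Psi_*+o_{\mathbb P}(1)),\qquad\|w_t\|\le e^{-\sqrt t}|c_t|\ \text{ whp}.$$
Since $u_L(t)\ge0$, we have $c_t>0$ whp. Passing from $L^2(B_L)$ to $L^1(B_L)$ costs only a factor $(2L)^{d/2}$. So whp $\|u(t)/c_t-\varphi_*\|_1$ is negligible.

Lemma 5.2(5) now gives the shape statement. It also gives $\log M(t)=\log c_t+O(\log\alpha)$. The joint limit follows from (6.5) and (5.7). ∎

## 7. Proof of Theorem 3

In this section, sites belong to $\mathbb Z^d$ and distances between sites are measured in the supremum norm. For a generalised eigenfunction $\psi$, put $F(x)=\|\psi\|_{D_x}$.

### 7.1 Multiscale analysis

Take a large integer $L_0$. Put $L_{k+1}=\lfloor L_k^{3/2}\rfloor$ and $E_0=4L_0$. We define sets $\Sigma_k(x)\subset[E_0,\infty)$ of bad energies. Each is a finite union of intervals and depends only on the noise in $B_{L_k}(x)$.

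Let $\Sigma_0(x)$ be empty if $\lambda_1(B_{L_0}(x))\le L_0$, and equal to $[E_0,\infty)$ otherwise.

For the inductive step, write $L=L_k$ and $L'=L_{k+1}$. Call $B=B_{L'}(x)$ *defective* if one of the following holds:

- $\lambda_1(B)>L$ or $N(B)>e^{\sqrt L}$;
- $B$ contains four disjoint cubes $B_L(y_j)$ with $\bigcap_j\Sigma_k(y_j)\neq\emptyset$.

If $B$ is defective, put $\Sigma_{k+1}(x)=[E_0,\infty)$. Otherwise, let $\Sigma_{k+1}(x)$ consist of all $E\ge E_0$ within $e^{-4\sqrt L}$ of the spectrum of some cube $B_j(y)\subset B$, with $j\in\mathbb N$ and $y\in\mathbb Z^d$.

**Lemma 7.1.** If $L_0$ is large enough, the following hold for all $k$.

**(a)** If $|x-y|\ge2L_k$, then $\mathbb P(\Sigma_k(x)\cap\Sigma_k(y)\ne\emptyset)\le L_k^{-40}$.

**(b)** If $\psi$ has eigenvalue $E\in[E_0,\infty)\setminus\Sigma_k(x)$, then $F(x)\le e^{-L_k}\max_{|y-x|\le L_k}F(y)$.

*Proof.* (a) The case $k=0$ follows from Proposition 3.2(a). Assume the bound at scale $L$. Split four disjoint cubes into two independent pairs, and use Proposition 3.2(a) and (d). This shows that a cube at scale $L'$ is defective with probability at most
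$$C(L')^{4d}L^{-80}+L^Ce^{-c\sqrt L}\le CL^{-62}.$$
Suppose two disjoint cubes are not defective but share a bad energy. Then they contain subcubes $U$ and $U'$ with $|\lambda_j(U)-\lambda_{j'}(U')|\le2e^{-4\sqrt L}$ for some $j,j'\le e^{\sqrt L}$. By independence and (P4), this has probability at most $L^Ce^{-2\sqrt L}$. The total is at most $(L')^{-40}$.

(b) We prove the bound with the factor $e^{-m_kL_k}$, where
$$m_0=2,\qquad m_{k+1}=m_k(1-400L_k/L_{k+1}).$$
All $m_k$ are at least $1$ when $L_0$ is large. The case $k=0$ is (4.3) with $s=L_0-1$.

Let $E\notin\Sigma_{k+1}(x)$. Call a site $y$ with $|y-x|\le L'-L$ *singular* if $E\in\Sigma_k(y)$. Since $B_{L'}(x)$ is not defective, the singular sites are covered by three cubes of radius $2L$.

Let $y$ be singular, with $|y-x|\le L'-50L$. Each of the three cubes meets at most one of the four shells
$$\{y':10jL-2\le|y'-y|\le10jL\},\qquad j=1,\dots,4.$$
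So some shell contains no singular site. Apply (4.4) in the corresponding cube $B_{10jL}(y)$, with $\delta=e^{-4\sqrt L}$ and $P=0$. Then apply the induction hypothesis on the shell. This gives
$$F(y)\le CL^{d/2}e^{5\sqrt L-L}\max_{|y'-y|\le42L}F(y')\le\tfrac12\max_{|y'-y|\le42L}F(y').\tag{7.1}$$

Assume $F(x)>0$ and start from $x$. Move to a maximiser in (7.1) at singular sites, and to a maximiser in the induction hypothesis at other sites. Since $F$ increases strictly, the chain reaches a site with $|y-x|>L'-50L$. That site still lies in $B_{L'}(x)$.

Steps from singular sites cover a set of distances from $x$ of measure at most $3\cdot88L$. So there are at least $(L'-314L)/L$ other steps, each gaining a factor $e^{-m_kL}$. This proves the claim at scale $L'$. ∎

By Borel–Cantelli, almost surely, for all large $k$,
$$\Sigma_k(x)\cap\Sigma_k(y)=\emptyset\quad\text{for all sites }x,y\in B_{10L_{k+1}}\text{ with }|x-y|\ge2L_k.\tag{7.2}$$

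Let $\psi\ne0$ be a generalised eigenfunction with eigenvalue $E\ge E_0$ and polynomially bounded $F$. Choose $x_0$ with $F(x_0)>0$. By Lemma 7.1(b), $E\in\Sigma_k(x_0)$ for all large $k$.

Suppose $4L_k\le|y-x_0|\le4L_{k+1}$. By (7.2), we may iterate Lemma 7.1(b) at least $\lfloor|y-x_0|/(2L_k)\rfloor$ times, starting from $y$. Hence
$$F(y)\le C_\psi(1+|y|)^{C}e^{-|y-x_0|/4}.\tag{7.3}$$
In particular, eigenfunctions of $H$ with eigenvalue at least $E_0$ have the decay stated in the theorem.

### 7.2 Pure point spectrum

Let $P(\cdot)$ be the spectral measure of $H$. Choose a continuous function $g$ with $1_{[1,\infty)}\le g\le1_{[0,\infty)}$. By Proposition 3.2(d), there are deterministic sites $x_L\in B_L$ such that
$$\mathbb E\operatorname{tr}\big(1_{D_{x_L}}g(H_{B_{2L}})1_{D_{x_L}}\big)\le C.$$
Translate $x_L$ to the origin, and apply Lemma 4.1 and Fatou's lemma. We get $\mathbb E\operatorname{tr}(1_{D_0}g(H)1_{D_0})\le C$. Put $w(x)=(1+|x|)^{-d}$. By stationarity,
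$$\nu(S)=\operatorname{tr}\big(wP(S)w\big)$$
is almost surely a finite measure on $[1,\infty)$. It has the same null sets as $P$.

We now use the standard eigenfunction expansion; see [KKS]. By the Radon–Nikodym theorem for trace class operators,
$$wP(S)w=\int_SA(E)\,\nu(dE),\qquad A(E)\ge0,\quad\operatorname{tr}A(E)=1.$$
For $v\in L^2$, put $\psi_E=w^{-1}A(E)v$. For compactly supported $f$,
$$\int_S\langle\psi_E,f\rangle\,\nu(dE)=\langle P(S)wv,f\rangle.$$
Apply this identity, for bounded $S$, to both $f$ and $T(s)f$. Let $v$, $f$ and $s$ range over countable dense sets. It follows that $\nu$-almost every $E$ has a nonzero generalised eigenfunction with polynomially bounded $F$. For $E\ge E_0$, it decays exponentially by (7.3).

Two such functions $\psi,\psi'$ with eigenvalues $E\neq E'$ are orthogonal. Indeed, with $B=B_L$ and $T=T(1)$,
$$\big(\cosh\sqrt E-\cosh\sqrt{E'}\big)\langle\psi,1_B\psi'\rangle=\langle1_{B^c}\psi,T1_B\psi'\rangle-\langle T1_B\psi,1_{B^c}\psi'\rangle .$$
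The right side involves only the values of $\psi$ and $\psi'$ within distance $1$ of $\partial B$. By Lemma 4.1, $\|T1_B\|\le L^C$, so the right side tends to zero.

Since $L^2$ is separable, there are only countably many such $E$. So $\nu$, and hence $P$, is purely atomic on $[E_0,\infty)$.

### 7.3 Dynamical localisation

Let $(\psi_j)$ be an orthonormal eigenbasis of the range of $P([E_0,\infty))$. Fix $x$, and let $2L_k\le|y-x|<2L_{k+1}$ with $k$ large. By (7.2), Lemma 7.1(b) applies to each $\psi_j$ at $x$ or at $y$. Therefore, for every $t$,
$$\big\|1_{D_y}e^{itH}P([E_0,\infty))1_{D_x}\big\|\le\sum_j\|\psi_j\|_{D_x}\|\psi_j\|_{D_y}\le e^{-L_k}\sum_j\|\psi_j\|^2_{B_{10L_{k+1}}}.$$
The last sum is at most $CL_{k+1}^{2d}\,\nu([1,\infty))$. Since $L_k\ge c|y-x|^{2/3}$, this proves Theorem 3. ∎
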